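\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\F}{\mathcal F}
\newcommand{\Iso}{\mathcal I}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\title[Failure of Alexandrov's theorem for crystals]{Flexibility of constant mean curvature sets\\ and the failure of Alexandrov's theorem for crystals}
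\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture that, for every convex integrand, finite unions of Wulff shapes are the only volume-constrained critical points of the surface energy among sets of finite perimeter. If the Wulff shape is a simplex of dimension at least seven, then critical points are $L^1$-dense among all sets of the same volume, and every number above the minimal energy is a critical value. The sets we construct have constant crystalline mean curvature, and their energy increases to first order under every volume-preserving variation other than a translation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Wulff's theorem identifies the minimizers of an anisotropic surface energy at fixed volume, and it needs no smoothness, ellipticity or symmetry of the integrand. Alexandrov's theorem \cite{Al} identifies the critical points when the energy is the area. Delgadino, Maggi, Mihaila and Neumayer \cite[Section 1.5]{DMMN} proposed that the second theorem, suitably formulated, should be as general as the first. Maggi \cite{Ma} then stated this as a precise conjecture on sets of finite perimeter, with crystalline energies as the main case of interest.

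In this paper we show that the conjecture is false. The counterexample occurs for the crystal with the fewest facets, the simplex, in every ambient dimension $n+1\ge7$. For this energy the constant mean curvature equation is flexible. Our main result, Theorem \ref{thm main}, says that any sufficiently regular set becomes a critical point after the removal of a subset of arbitrarily small volume. In Theorem \ref{thm dense} we deduce that critical points are dense and that critical values fill a half-line.

We recall the conjecture and the positive results in Section \ref{section rigidity}. The main theorem and the ideas of its proof are presented in Section \ref{section flexibility}, and its consequences in Section \ref{section values}.

\subsection{Rigidity of critical points}\label{section rigidity}
As in \cite{DMMN}, a \emph{convex integrand} is a convex, positively one-homogeneous function $F$ on $\R^{n+1}$ which is positive away from the origin. It need not be even. The energy of a set of finite perimeter $E$, with reduced boundary $\pa^*E$ and outer normal $\nu_E$, and its isoperimetric ratio are
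\[
\F(E)=\int_{\pa^*E}F(\nu_E)\,d\Hn\,,\qquad \Iso(E)=\frac{\F(E)}{|E|^{n/(n+1)}}\,.
\]
The minimizers of $\Iso$ are the translations and dilations of the \emph{Wulff shape} $K$, the open convex set whose support function is $F$; see \cite{Ta,FM}.

Let $f_t$ be a smooth curve of diffeomorphisms with $f_0=\Id$ and initial velocity $X\in C^\infty_c(\R^{n+1};\R^{n+1})$. Then $\F(f_t(E))$ is the integral over $\pa^*E$ of $F(\mathrm{cof}(\nabla f_t)\,\nu_E)$. By convexity it has a right derivative at $t=0$, namely
\begin{equation}\label{first variation}
\de\F(E)[X]=\int_{\pa^*E}\max_{y\in\pa F(\nu_E)}\big(F(\nu_E)\Div X-\nu_E\cdot\nabla X\,y\big)\,d\Hn\,.
\end{equation}
We say that $E$ is a \emph{volume-constrained critical point} if
\begin{equation}\label{critical}
\de\F(E)[X]\ge0\qquad\text{whenever}\qquad\int_E\Div X=0\,.
\end{equation}
When $F$ is $C^1$ this is the usual vanishing of the first variation. When $K$ is a polytope, $\de\F(E)$ is in general only sublinear, already for $E=K$, and \eqref{critical} is the natural substitute. The conjecture of \cite{Ma}, which is also recalled in the introduction of \cite{DKS}, is the following.

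\begin{conjecture}
For every convex integrand, a volume-constrained critical point of finite perimeter and finite volume is equivalent to a finite union of Wulff shapes.
\end{conjecture}

For the area functional this was proved by Delgadino and Maggi \cite{DM}. For smooth elliptic integrands it was proved by He, Li, Ma and Ge \cite{HLMG} among smooth sets. De Rosa, Kolasi\'nski and Santilli \cite{DKS} treated smooth elliptic norms among sets with $\Hn(\overline{\pa^*E}\setminus\pa^*E)=0$. Morgan \cite{Mo} obtained a result for planar curves with no regularity assumption on the integrand. For degenerate integrands, \cite[Theorem 1.4]{DMMN} and its recent improvement by Santilli \cite{Sa} show that suitable limits of almost-critical points of elliptic approximations are unions of Wulff shapes. In the opposite direction, Jikumaru and Koiso \cite{JK} found embedded equilibria other than Wulff shapes for integrands that are not convex.

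\subsection{The crystalline setting and the flexibility theorem}\label{section flexibility}
A \emph{Cahn--Hoffman field} on a set $E$ of locally finite perimeter is a Borel map $z$ with $z\in\pa F(\nu_E)$ at $\Hn$-a.e.\ point of $\pa^*E$. Its \emph{surface stress} is the matrix-valued measure
\[
T_{E,z}=\big((z\cdot\nu_E)\,\Id-\nu_E\otimes z\big)\,\Hn\llcorner\pa^*E\,.
\]
We say that $E$ has \emph{constant mean curvature} $\lambda$ if, for some Cahn--Hoffman field $z$,
\begin{equation}\label{cmc}
\Div\big(T_{E,z}-\lambda\,1_E\,\Id\big)=0\qquad\text{in }\R^{n+1}\,.
\end{equation}
Taking $y=z$ in \eqref{first variation} then gives $\de\F(E)[X]\ge\lambda\int_E\Div X$, so such a set is a volume-constrained critical point.

We call $\Omega$ \emph{regular} if it is a nonempty bounded open set of finite perimeter, $|\pa\Omega|=0$, and some smooth vector field on $\R^{n+1}$ restricts to a Cahn--Hoffman field on $\Omega$. The Wulff shape is regular, with $z(x)=x$.

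\begin{theorem}\label{thm main}
Let $n+1\ge7$, let the Wulff shape $K$ of $F$ be a simplex with barycenter at the origin, and let $\Omega$ be a connected regular set. There is a constant $\gamma_0(\Omega)$, with $\gamma_0(K)=\Iso(K)$, such that for every $\gamma>\gamma_0(\Omega)$ and $\e>0$ one can find a set of finite perimeter $E\subset\Omega$ with
\[
|\Omega\setminus E|<\e\,,\qquad \Iso(E)=\gamma\,,
\]
and with the following properties:
\begin{enumerate}
\item[(i)] $E$ has constant mean curvature, and thus is a volume-constrained critical point;
\item[(ii)] the support of $\Hn\llcorner\pa^*E$ is $\overline\Omega$;
\item[(iii)] $\de\F(E)[X]>0$ whenever $\int_E\Div X=0$ and $X$ is not constant on $\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), $E$ contains no ball, even up to a null set, so it is not equivalent to any union of Wulff shapes. By (iii), applied to $X$ and $-X$, we have $\F(f_t(E))>\F(E)$ for all small $t\ne0$ along every volume-preserving curve whose initial velocity is not constant on $\Omega$. Hence the conjecture also fails for sets that are strictly stable in this sense. The position of the barycenter is only a normalization: translating $K$ adds a linear function to $F$, which does not change the energy of bounded sets.
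\end{remark}

The proof is by convex integration. Borrowing the notion of subsolution from the work of De Lellis and Sz\'ekelyhidi \cite{DS} on the Euler equations, we relax \eqref{cmc} to
\[
\Div\big(T_{E,z}-\lambda\,1_E\,\Id+R\big)=0\,,
\]
where the bulk stress $R$ takes values in the interior of a convex cone $\CC$. One can think of $R$ as the tension of surfaces that have not yet been built. A regular set solves the relaxed problem if $\lambda$ is large, and our task is to replace $R$ by true boundary.

The cone $\CC$ is generated by finitely many matrices $S_\s$. Each of them is the average stress of a stationary stack of corrugated films with spacing of order one. The films must be closed off at their edges, and the forces arising there must be absorbed by the rest of $R$. We show that, in a cell of size $w$, a background stress of size $\Theta/w$ in the interior of $\CC$ is enough to do this, with $\Theta$ \emph{independent of the number of films}. However, we can only work at scales where $R$ is almost constant, and at those scales $w|R|$ is small.

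We overcome this by concentrating $R$. The kernel of each $S_\s$ has dimension at least three, so this part of the stress can be focused onto tubes of codimension three, with spacing $h$ and width $w=h/L$. Three further matrices, each with a kernel of dimension at least two, are focused onto three families of codimension two that cross along the tubes. Their sum is interior to $\CC$ and has size $L^2$ on the tubes. Since $wL^2=hL$, we reach $wL^2=\Theta$ while $h\to0$. With one dimension fewer in the kernels we would only get $wL=h$.

Such large kernels are possible because the simplex is far from symmetric. They violate the rank requirement in the atomic condition of De Philippis, De Rosa and Ghiraldin \cite{DDG}, which yields a Michael--Simon inequality \cite{DGPR}. Firester and Tsiamis \cite{FT} have proved that inequality, and with it lower density bounds that exclude (ii), for all even convex $C^1$ integrands. For concentrations of divergence-free fields in general, see \cite{GR,ANV}. Our tubes are similar in spirit to the Mikado fields of \cite{DaS,MS}, and we localize them by repeated integration by parts, as in \cite{MSa}. The additional difficulty here is that the localization errors are unbounded, so they have to be tangent to the appropriate faces of $\CC$.

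\subsection{Critical values and density of critical points}\label{section values}
A union of $N$ separated equal Wulff shapes of total volume $|K|$ has energy $N^{1/(n+1)}\F(K)$. One would thus expect a discrete set of critical values, with a gap above the minimum. Instead we have the following.

\begin{theorem}\label{thm dense}
Let $n$ and $F$ be as in Theorem \ref{thm main}.
\begin{enumerate}
\item[(i)] The energies of the volume-constrained critical points of volume $|K|$ fill the half-line $[\F(K),\infty)$. Each value is attained arbitrarily close to $K$ in $L^1$.
\item[(ii)] Every measurable set of finite positive volume is an $L^1$-limit of bounded volume-constrained critical points of the same volume.
\end{enumerate}
\end{theorem}

At the end of \cite[Section 1.5]{DMMN} it is asked whether every Lipschitz critical point is a limit of smooth almost-critical points satisfying the assumptions of \cite[Theorem 1.4]{DMMN}. By that theorem, the sets in Theorem \ref{thm main} are not such limits. So, among sets of finite perimeter, criticality in the sense of \eqref{critical} does not imply criticality by elliptic approximation. Our construction makes no claim about even integrands, Lipschitz sets, or ambient dimensions below seven.

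\section{Basic facts on stresses and simplices}\label{section basic}

We write $(a\otimes b)q=(b\cdot q)\,a$ and $M:M'=\tr(M^TM')$. The divergence of a matrix field is taken row by row and in the sense of distributions, so that $\Div(a\otimes V)=(\Div V)\,a$ for constant $a$. The open $r$-neighborhood of a set $D$ is $N_r(D)$. A function on $\R^{n+1}$ is \emph{tame} if it is bounded and continuous at almost every point.

If $G$ is a bounded set of finite perimeter with normal $\nu$, and $y$ and $X$ are smooth vector fields, then
\begin{equation}\label{smooth field}
\begin{split}
\int_{\pa^*G}\big((y\cdot\nu)\Id-\nu\otimes y\big):\nabla X\,d\Hn
&=\int_G\big((\Div y)\Id-\nabla y^T\big):\nabla X\\
&=\int_{\pa^*G}\big((\Div y)\nu-\nabla y^T\nu\big)\cdot X\,d\Hn\,.
\end{split}
\end{equation}
Indeed, $\Div((\Div X)y-\nabla X\,y)=\Div X\Div y-\tr(\nabla X\nabla y)$ is symmetric in $X$ and $y$.

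The trace of $T_{E,z}$ is $nF(\nu_E)\,\Hn\llcorner\pa^*E$. If $T_{E,z}+Z$ is divergence-free and compactly supported, testing with $X(x)=x$ therefore gives
\begin{equation}\label{trace}
n\,\F(E)+\int\tr Z=0\,.
\end{equation}
The equation $\Div(T_{E,z}+Z)=0$ is preserved when $E$, $z$, $Z$ are replaced by
\begin{equation}\label{scaling}
wE\,,\qquad z(\cdot/w)\,,\qquad w^{-1}Z(\cdot/w)\qquad(w>0)\,.
\end{equation}

If $\Phi:\R^{n+1}\times\R^{n+1}\to\R^{n+1}$ is bilinear and alternating, we denote by $\Phi(q)$ the matrix of $\Phi(q,\cdot)$. By the symmetry of second derivatives,
\begin{equation}\label{null}
\Div\Phi(D\varphi)=0\qquad\text{for every distribution }\varphi\,.
\end{equation}
If $Bp=0$ and $p\ne0$, then $B=\Phi(p)$ for some such $\Phi$. Just choose $e$ with $p\cdot e=1$ and set $\Phi(q,q')=(q\cdot e)Bq'-(q'\cdot e)Bq$.

From now on $F$ is as in Theorem \ref{thm main}, $d=n+2\ge8$ and $I=\{1,\dots,d\}$. Let $v_i$, $i\in I$, be the vertices of $K$, and write the corresponding barycentric coordinates as $(1-\xi_i\cdot x)/d$. Then $K=\{x:\xi_i\cdot x<1\ \forall i\}$, $F(\nu)=\max_i v_i\cdot\nu$, and
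\begin{equation}\label{simplex}
\xi_i\cdot v_j=1-d\,\de_{ij}\,,\qquad\sum_i\xi_i=\sum_iv_i=0\,,\qquad\sum_i\xi_i\otimes v_i=-d\,\Id\,.
\end{equation}
Up to a factor, $\sum_i\xi_i=0$ is the only linear relation among the $\xi_i$. The subdifferential $\pa F(\xi_i)$ is the convex hull of $\{v_j:j\ne i\}$, and the differences of these vertices span $\xi_i^\perp$.

For $f\in\R^I$ we set $[f]=-\frac1d\sum_if(i)\,\xi_i$. Thus $[f]=0$ exactly when $f$ is constant, and $[f]\cdot v_j$ equals $f(j)$ minus the mean of $f$. The indicator of $\{l\}$ is denoted by $1_l$. To a stochastic matrix $P$ on $I$ with zero diagonal we associate
\[
S_P=\Id-\frac1d\sum_{i,j}P_{ij}\,\xi_i\otimes v_j\,.
\]
By \eqref{simplex},
\begin{equation}\label{SP}
S_P[f]=[f+Pf]\,,\qquad\tr S_P=n\,.
\end{equation}
If $\s:I\to I$ has no fixed points and $P_{i\s(i)}=1$ for all $i$, we write $S_\s$ for $S_P$. Finally, let
\[
\TT_l=\{\xi_l\otimes e:\ \xi_l\cdot e=0\}\,,\qquad l\in I\,.
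\]
This is the space of directions in which $S_P$ moves when row $l$ of $P$ varies. If $\sum_l\xi_l\otimes e_l=0$ with $\xi_l\cdot e_l=0$, then the $e_l$ are all equal, and hence all zero. Since $dn=(n+1)^2-1$, the space of traceless matrices is the direct sum of the $\TT_l$.

\section{Proof of the main theorem}

Section \ref{section cone} introduces the cone $\CC$ and contains all the linear algebra. It is the only place where the assumption $n+1\ge7$ is needed. The films are built in Section \ref{section films} and closed off in Section \ref{section closing}, with the help of a large background stress that is produced in Section \ref{section concentration}. We combine these tools in Section \ref{section subsolutions} and carry out the iteration in Section \ref{section final}.

\subsection{The cone of degenerate stresses}\label{section cone}
Let $\GG$ be the set of maps $\s:I\to I$, not necessarily injective, that have no cycle of odd length and at least three cycles of length two. Let $\CC$ be the convex cone generated by $\{S_\s:\s\in\GG\}$, and let $\CC^\circ$ be its interior in the space of all matrices. Then $\CC+\CC^\circ\subset\CC^\circ$, and by \eqref{SP}
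\begin{equation}\label{trace controls}
|M|\le C\tr M\qquad\forall M\in\CC\,.
\end{equation}

We say that $l\in I$ is \emph{free} at $M\in\CC$ if $M+Y\in\CC$ for all small $Y\in\TT_l$. In that case $l$ is also free at $tM+M'$ for all $t>0$ and $M'\in\CC$. By convexity, if the indices in $I'\subset I$ are free at $M$ and $Y\in\bigoplus_{l\in I'}\TT_l$ is small, then $M+Y$ lies in $\CC$ and the same indices are free at $M+Y$. In particular,
\begin{equation}\label{all free}
\text{if every index is free at $M$, then $M\in\CC^\circ$.}
\end{equation}

A stochastic matrix $P$ is \emph{admissible} if every map $\s$ with $\prod_iP_{i\s(i)}>0$ belongs to $\GG$. Then $S_P=\sum_\s\big(\prod_iP_{i\s(i)}\big)S_\s\in\CC$. If moreover $P_{lj}>0$ for all $j\ne l$, then $l$ is free at $S_P$, because small changes of these entries preserve admissibility.

\begin{lemma}\label{lemma algebra}
We have $\Id\in\CC^\circ$. Moreover, for every $\s\in\GG$ there is $S^*\in\CC$ with the following properties.
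\begin{enumerate}
\item[(a)] There are a basis $\{p_j\}$ of $\R^{n+1}$ and matrices $B_j\in\CC$ such that $B_jp_j=0$ and $tS^*+t'B_j\in\CC^\circ$ for all $j$ and all $t,t'>0$.
\item[(b)] Let $S=tS^*+t'S_\s$ with $t>0$ and $t'\ge0$. There are vectors $q_1,q_2,q_3$, matrices $A_1,A_2,A_3\in\CC$ and a map $\kappa:I\to\{1,2,3\}$ such that
\[
Sq_j=0\quad\text{for all }j\,,\qquad A_kq_j=0\quad\text{for }j\ne k\,,
\]
and such that, for every $l\in I$, the index $l$ is free at $A_{\kappa(l)}$ and the vectors $q_1,q_2,q_3,\xi_l$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step one}: We define $S^*$. Let $\{a_k,b_k\}$, $k=1,2,3$, be three cycles of $\s$, and let $U$ be the set of the remaining indices. Since $d\ge8$, we can pick distinct $a_4,b_4\in U$. For $k\le4$ set $e_k=(v_{a_k}-v_{b_k})/2$. Then $[f]\cdot e_k=(f(a_k)-f(b_k))/2$, and
\begin{equation}\label{corrector}
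[g]\otimes e_k\in\bigoplus_{l:\,g(l)\ne0}\TT_l\qquad\text{if }g(a_k)=g(b_k)=0\,.
\end{equation}
We say that $P$ sends $i$ to $j$ if $P_{ij}=1$, and that it swaps a pair if it sends each element to the other. For $l\in U$, let $P^l$ swap the first three pairs, send every index of $U\setminus\{l\}$ to $a_1$, and have $P^l_{lj}=1/(d-1)$ for $j\ne l$. This matrix is admissible. Hence every index in $U$ is free at $S^*=\sum_{l\in U}S_{P^l}$.

\medskip

\noindent\emph{Step two}: We prove (a). For $l\notin\{a_4,b_4\}$, let $\tilde P^l$ swap $\{a_4,b_4\}$ and two of the first three pairs, chosen so as not to contain $l$. Let its row $l$ be uniform off the diagonal, and let it send every remaining index into those two pairs. This matrix is admissible, and $\tilde P^lf=-f$ for $f=1_{a_4}-1_{b_4}$. So $B=\sum_lS_{\tilde P^l}$ annihilates $p=[f]$, and every index other than $a_4,b_4$ is free at $B$.

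For $j\notin\{a_4,b_4\}$ we have $B[1_j]=[g_j]$, where $g_j=\sum_l(1_j+\tilde P^l1_j)$ vanishes at $a_4$ and $b_4$. For small $\tau>0$ set
\[
p_j=p+\tau[1_j]\,,\qquad B_j=B-\tau\,[g_j]\otimes e_4\,.
\]
Since $p_j\cdot e_4=1$, we have $B_jp_j=0$. By \eqref{corrector}, $B_j\in\CC$ and every index other than $a_4,b_4$ is free at $B_j$. We add $(p,B)$ to the list of these $n$ couples $(p_j,B_j)$. The vectors then form a basis, and (a) follows from \eqref{all free} because $a_4$ and $b_4$ are free at $S^*$.

In particular $\CC^\circ$ is not empty, so it contains the average of all the generators. As $\GG$ is invariant under relabeling of $I$, this average is $S_P$ with $P_{ij}=1/(d-1)$ for $i\ne j$. By \eqref{SP} it equals $\frac{d-2}{d-1}\,\Id$. Thus $\Id\in\CC^\circ$.

\medskip

\noindent\emph{Step three}: We prove (b). Here $j$ and $k$ range over $\{1,2,3\}$. The matrix $S$ is a positive multiple of $S_P$ for some stochastic $P$ that swaps the first three pairs. The Ces\`aro means of the sequence $(-P)^r(1_{a_j}-1_{b_j})$, $r\ge0$, are bounded. Any limit point $f_j$ of these means satisfies $Pf_j=-f_j$ and agrees with $1_{a_j}-1_{b_j}$ on $I\setminus U$. So $q_j=[f_j]$ satisfies $Sq_j=0$ and $q_j\cdot e_k=\de_{jk}$.

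If $\xi_l$ were in the span of the $q_j$, we would have $1_l=c+\sum_jc_jf_j$. Then $1_l$ would have the same mean $c$ on each of the three pairs, which forces $l\in U$ and $c=0$. Evaluating at $a_j$ would give $c_j=0$, a contradiction.

Now fix $k$. Let $\hat P^k$ swap $\{a_4,b_4\}$ and the two pairs $\{a_j,b_j\}$ with $j\ne k$, and let it send $U\setminus\{a_4,b_4\}$ to $a_4$. Choose its rows $a_k$ and $b_k$ positive off the diagonal and such that $\hat P^kf_j$ vanishes at $a_k$ and $b_k$ for $j\ne k$. To obtain such a row, start from equal weights, add weight at $a_j$ or $b_j$ until the weighted sum of $f_j$ is zero, and normalize. The two adjustments do not affect each other.

A map compatible with $\hat P^k$ has as its cycles the three swapped pairs and possibly $\{a_k,b_k\}$. So $\hat P^k$ is admissible, and $a_k,b_k$ are free at $S_{\hat P^k}$. For $j\ne k$ the function $g_{kj}=f_j+\hat P^kf_j$ vanishes on $I\setminus U$. Set
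\[
A_k=S_{\hat P^k}+\Big(\Lambda S-\sum_{j\ne k}[g_{kj}]\otimes e_j\Big)\,.
\]
Then $A_kq_j=0$ for $j\ne k$. If $\Lambda$ is large, then by \eqref{corrector} the term in parentheses lies in $\CC$ and all indices in $U$ are free at it. We conclude by setting $\kappa(a_k)=\kappa(b_k)=k$, and $\kappa=1$ on $U$.
\end{proof}

\subsection{Corrugated films}\label{section films}
We say that $(E,z)$ \emph{has $\s$-facets} in a set $O$ if, for every $i\in I$, the points of $O\cap\pa^*E$ at which $\nu_E=\xi_i/|\xi_i|$ and $z=v_{\s(i)}$ form a set of positive $\Hn$-measure.

\begin{proposition}\label{proposition films}
There is a constant $C_1=C_1(K)$ with the following property. Let $\s\in\GG$, $\de>0$, and let $D$ be a bounded open set. Then there are a finite union of open simplices $G\subset N_{C_1\de}(D)$, a Cahn--Hoffman field $z$ on $G^\sharp=G$, and a tame matrix field $W$ such that
\[
\Div T_{G^\sharp,z}=\Div W\,,\qquad|W|\le\frac{C_1}\de\,,\qquad W=\frac{1_D}\de\,S_\s\quad\text{outside }N_{C_1\de}(\pa D)\,.
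\]
If $D\not\subset N_{C_1\de}(\pa D)$, then $(G^\sharp,z)$ has $\s$-facets in $D$. The same statement holds with $G^\sharp=\R^{n+1}\setminus G$.
\end{proposition}

\begin{proof}
The outer normal of $\R^{n+1}\setminus(-G)$ at $x$ is $\nu_G(-x)$. So the last assertion follows by applying the first one to $-D$ and composing $1_G$, $z$ and $W$ with $x\mapsto-x$. By \eqref{scaling} we may take $\de=1$. The constants in this proof depend only on $K$.

\medskip

\noindent\emph{Step one}: We introduce a grid. Set
\[
\theta_i(x)=\xi_i\cdot x+\frac1{2d}\,,\qquad k_i=\lfloor\theta_i\rfloor\,,\qquad\Gamma_i=\{\theta_i\in\Z\}\,.
\]
Since $\sum_i\theta_i=1/2$, we have
\begin{equation}\label{sum k}
1-d\le\sum_ik_i\le0\,.
\end{equation}
The set $K_x=\{y:k_i(y)\le k_i(x)\ \forall i\}$ is an open simplex homothetic to $K$, and $x\in K_x\subset x+K$. Only finitely many of these simplices meet a given bounded set. Any union of them has its boundary in $\bigcup_i\Gamma_i$, and its outer normal is $\xi_i/|\xi_i|$ at $\Hn$-a.e.\ point of its reduced boundary lying on $\Gamma_i$.

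At every point some $\theta_i$ is at distance at least $1/(2d)$ from $\Z$. Hence
\[
z^0=\frac{\sum_j\sin^2(\pi\theta_j)\,v_j}{\sum_j\sin^2(\pi\theta_j)}
\]
is smooth and has bounded gradient. On $\Gamma_i$ it takes values in $\pa F(\xi_i)$. So $z^0$ is a Cahn--Hoffman field on every union of simplices $K_x$.

\medskip

\noindent\emph{Step two}: We construct a stationary stack of films. Since $\s$ has no odd cycles, there is a partition $I=I_+\cup I_-$ with $\s(I_\pm)\subset I_\mp$. Define
\[
u_\pm=\Big\lceil\frac1d\sum_{i\in I_\pm}k_i\Big\rceil\,,\qquad\ell_\pm(x)=\frac1d\sum_{i\in I_\pm}\xi_i\cdot x\,,\qquad\Sigma=\{u_++u_-=0\}\,.
\]
Then $|u_\pm-\ell_\pm|\le2$. By \eqref{sum k}, $u_++u_-$ takes only the values $0$ and $1$. It follows that $1_\Sigma=1-u_+-u_-$, and that $K_x\subset\Sigma$ for every $x\in\Sigma$.

We can write $Du_\pm=\sum_{i\in I_\pm}\xi_i\,\mu_i$, where $\mu_i$ is a nonnegative measure carried by $\Gamma_i$. Since $-D1_\Sigma=\sum_i\xi_i\,\mu_i$, we have $\mu_i=|\xi_i|^{-1}\Hn\llcorner(\pa^*\Sigma\cap\Gamma_i)$. Let $z^1=v_{\s(i)}$ on $\Gamma_i$. This is also a Cahn--Hoffman field on every union of simplices $K_x$, and
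\[
T_{\Sigma,z^1}=\sum_i\big(\Id-\xi_i\otimes v_{\s(i)}\big)\,\mu_i\,.
\]
If $i,j\in I_+$, then $\s(i)\ne j$, and therefore
\[
\big(\Id-\xi_i\otimes v_{\s(i)}\big)\,\xi_j=\xi_j-\xi_i\,,
\]
which is antisymmetric in $i$ and $j$. The vectors $\xi_i$, $i\in I_+$, are linearly independent. By completing them to a basis we find an alternating map $\Phi_+$ with $\Phi_+(\xi_i)=\Id-\xi_i\otimes v_{\s(i)}$ for $i\in I_+$. Defining $\Phi_-$ in the same way, we get
\begin{equation}\label{stack}
T_{\Sigma,z^1}=\Phi_+(Du_+)+\Phi_-(Du_-)\,,\qquad S_\s=\Phi_+(\nabla\ell_+)+\Phi_-(\nabla\ell_-)\,.
\end{equation}
In particular, $\Div T_{\Sigma,z^1}=0$ by \eqref{null}.

Each $\mu_i$ charges every ball of a suitable radius $C$. Indeed, if $i\in I_+$, say, there is a translation that increases $\theta_i$ by $d$ and leaves $\theta_j$ unchanged for the other $j\in I_+$. Along it $u_+$ increases by one, and it can jump only on $\Gamma_i$.

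\medskip

\noindent\emph{Step three}: We truncate the stack. Let $G=\bigcup_{x\in\Sigma\cap D}K_x$, so that $G\cap D=\Sigma\cap D$ and $G\subset D+K$. Choose $\chi\in C^\infty_c(D;[0,1])$ with $\chi=1$ on $D\setminus N_1(\pa D)$ and $|\nabla\chi|\le C$. Then $z=\chi z^1+(1-\chi)z^0$ is a Cahn--Hoffman field on $G$. With $y=(1-\chi)z^0$,
\[
T_{G,z}=\chi\,T_{\Sigma,z^1}+\big((y\cdot\nu_G)\Id-\nu_G\otimes y\big)\,\Hn\llcorner\pa^*G\,.
\]
By step two and \eqref{smooth field}, for all test fields $X$,
\begin{equation}\label{force}
\int\nabla X:dT_{G,z}=\int_{\pa^*G}f\cdot X\,d\Hn\,,
\end{equation}
where $|f|\le C$, $f$ is smooth on each facet, and $f=0$ on $D\setminus N_2(\pa D)$. The assertion on $\s$-facets follows from the end of step two if $C_1$ is large.

\medskip

\noindent\emph{Step four}: We replace $T_{G,z}$ by a bounded field. Fix a unit vector $e$ with $\xi_i\cdot e\ne0$ for all $i$, and let $\tau_t$ denote the push-forward of measures under $x\mapsto x+te$. Set
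\[
W_1=\int_0^1\tau_t\Big(T_{G,z}-(1-t)\,(f\otimes e)\,\Hn\llcorner\pa^*G\Big)\,dt\,.
\]
A unit segment parallel to $e$ crosses $\bigcup_i\Gamma_i$ at most $C$ times, always at one of finitely many nonzero angles. Hence $W_1$ is a piecewise smooth function with $|W_1|\le C$, and it vanishes outside $N_C(D)$.

Given $X$, the average $\bar X=\int_0^1X(\cdot+te)\,dt$ satisfies $\bar X-X=\int_0^1(1-t)\nabla X(\cdot+te)\,e\,dt$. Using \eqref{force} for $\bar X-X$, we find
\[
\int W_1:\nabla X=\int\nabla\bar X:dT_{G,z}-\int_{\pa^*G}f\cdot(\bar X-X)\,d\Hn=\int\nabla X:dT_{G,z}\,.
\]
The functions $\bar u_\pm=\int_0^1u_\pm(\cdot-te)\,dt$ are piecewise affine and Lipschitz, with $|\nabla\bar u_\pm|+|\bar u_\pm-\ell_\pm|\le C$. By \eqref{stack}, $W_1=\sum_\pm\Phi_\pm(\nabla\bar u_\pm)$ on $D\setminus N_4(\pa D)$. Thanks to \eqref{null} and \eqref{stack}, the field
\[
W=W_1-\sum_\pm\Phi_\pm\big(\nabla(\chi\,(\bar u_\pm-\ell_\pm))\big)
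\]
has all the required properties.
\end{proof}

\subsection{Closing off the films}\label{section closing}
For each $\s\in\GG$ we multiply the matrices $S^*$ and $B_j$ of Lemma \ref{lemma algebra} by a large constant, once and for all, so that
\begin{equation}\label{margin}
S^*+B_j+M\in\CC\qquad\text{for all $j$ and all $|M|\le C_1$}\,.
\end{equation}
In the next statement it is essential that $\Theta$ does not depend on $\de$.

\begin{proposition}\label{proposition closing}
Let $\s\in\GG$ and $S=S^*+tS_\s$ with $t\ge0$. Let $A\in\CC^\circ$, $\e\in(0,1)$, and let $\Pi$ be an open parallelepiped. There are $\Theta>0$ and a finite union of cubes $D'\subset\Pi$, with $|D'|>(1-\e)|\Pi|$, such that the following holds for all small $\de>0$ and for either choice $G^\sharp=G$ or $G^\sharp=\R^{n+1}\setminus G$.

There are a finite union of simplices $G\Subset\Pi$, a Cahn--Hoffman field $z$ on $G^\sharp$, and a tame field $Z$ with compact support in $\Pi$, such that $(G^\sharp,z)$ has $\s$-facets in $\Pi$,
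\[
\Div(T_{G^\sharp,z}+Z)=0\,,\qquad\F(G^\sharp)\ge(1-\e)\frac{|\Pi|}\de\,,
\]
and
\begin{equation}\label{closing}
\frac{S+S_\s}\de+\frac\Theta2\,A+Z-\frac{1_{D'}}\de\,S\in\CC\qquad\text{a.e. in }\Pi\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $D\Subset\Pi$ be a finite union of open parallelepipeds whose faces are orthogonal to vectors of the basis $\{p_j\}$, with $|D|>(1-\e)|\Pi|$. Choose $D'\Subset D$ as in the statement, and $\chi\in C_c^\infty(\Pi;[0,1])$ equal to one near $\overline D$. The boundary of $D$ is covered by finitely many hyperplanes $\{p_{j(r)}\cdot x=c_r\}$. Let $N^r$ be the $C_1\de$-neighborhood of the $r$-th hyperplane. Let $\psi_r$ be the truncation of $(p_{j(r)}\cdot x-c_r)/\de$ at the levels $\pm C_1|p_{j(r)}|$, and let $\Phi_r$ be alternating with $\Phi_r(p_{j(r)})=B_{j(r)}$. The field
\[
H=\sum_r\Phi_r\big(\nabla(\chi\psi_r)\big)=\frac\chi\de\sum_r1_{N^r}B_{j(r)}+H_0\,,\qquad H_0=\sum_r\psi_r\,\Phi_r(\nabla\chi)\,,
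\]
is divergence-free, and $H_0$ is bounded independently of $\de$. We fix $\Theta$ so large that $\frac\Theta2A+H_0\in\CC$ everywhere, for every $\de$.

Take $G$, $z$, $W$ from Proposition \ref{proposition films} and set $Z=H-W$. For small $\de$, the layer $N_{C_1\de}(\pa D)$ is disjoint from $D'$ and contained in $\{\chi=1\}\cap\bigcup_rN^r$. So \eqref{closing} holds in this layer by \eqref{margin}. Outside the layer it holds because $W=\de^{-1}1_DS_\s$. Finally, \eqref{trace} gives $\F(G^\sharp)=\frac1n\int\tr W=|D|/\de+O(1)$ as $\de\to0$.
\end{proof}

\subsection{Concentration in codimension three}\label{section concentration}

\begin{proposition}\label{proposition concentration}
Let $S$ be as in Lemma \ref{lemma algebra}(b), let $R_0\in\CC^\circ$, $\e\in(0,1)$, and let $Q$ be an open cube. There are $A\in\CC^\circ$ and an open parallelepiped $\Pi$ such that the following holds for every $\Theta>0$ and every sufficiently large integer $L$, depending also on $\Theta$.

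There are a tame divergence-free field $V$ with compact support in $Q$, and a set $O\subset Q$ which is a finite disjoint union of translates of $(\Theta/L^2)\,\Pi$, such that $(1-\e)|Q|\le L^3|O|\le|Q|$ and
\begin{equation}\label{concentration}
S+R_0+V-1_O\,\big(L^3S+L^2A\big)\in\CC\qquad\text{a.e. in }Q\,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step one}: We fix the notation. Take $q_j$, $A_k$ and $\kappa$ from Lemma \ref{lemma algebra}(b). For $J\subset\{1,2,3\}$ set
\[
M_J=\eta\sum_{k\notin J}A_k\quad\text{if }|J|\le2\,,\qquad M_{\{1,2,3\}}=S\,,
\]
where $\eta>0$ is so small that $R_1=R_0-\sum_{|J|\le2}M_J\in\CC^\circ$. Then $M_Jq_j=0$ for $j\in J$, and $l$ is free at $M_J$ whenever $\kappa(l)\notin J$. By \eqref{all free},
\[
A=\frac12\sum_{|J|=2}M_J=\frac\eta2\,(A_1+A_2+A_3)\in\CC^\circ\,.
\]
Complete $q_1,q_2,q_3$ to a basis $q_1,\dots,q_{n+1}$, and let $\Pi=\{0<q_j\cdot x<1\ \forall j\}$. Choose a cube $Q'\Subset Q$ with $|Q'|>(1-\e)|Q|$. Let $\chi_0=1$, and choose $\chi_1,\chi_2,\chi_3\in C_c^\infty(Q;[0,1])$ with $\chi_r=1$ on $\spt\chi_{r+1}$ and $\chi_3=1$ on $Q'$.

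Set $h=\Theta/L$ and $w=h/L$. Let $m$ be the $h$-periodic function on $\R$ that equals $L$ on $(0,w)$ and $0$ on $[w,h]$. It has mean one. We write
\[
m_j(x)=m(q_j\cdot x)\,,\qquad m_J=\prod_{j\in J}m_j\,,\qquad m_\emptyset=1\,.
\]
Taking three successive primitives with mean zero, we find an $h$-periodic function $\Psi$ with $\Psi'''=m-1$ and
\[
|\Psi''|\le h\,,\qquad|\Psi'|\le h^2\,,\qquad|\Psi|\le h^3\,.
\]
Below we assume $h\le1$, and $C$ does not depend on $L$.

\medskip

\noindent\emph{Step two}: We construct a tame divergence-free field with compact support in $Q$, of the form
\begin{equation}\label{V}
V=\sum_{J\ne\emptyset}\chi_{|J|}\,(m_J-1)\,M_J+Y_0+\sum_{l\in I}Y_l\,,
\end{equation}
where
\begin{equation}\label{errors}
|Y_0|\le Ch^3L^2\,,\qquad Y_l\in\TT_l\,,\qquad|Y_l|\le Ch\sum_{J\not\ni\kappa(l)}\chi_{|J|}\,m_J\,.
\end{equation}
Fix $J\ne\emptyset$ and write $\chi=\chi_{|J|}$. By \eqref{simplex}, $M_J=\sum_l\xi_l\otimes s_l$ with $s_l=-M_J^Tv_l/d$. We have $q_j\cdot s_l=0$ for all $j\in J$.

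Now fix $l$ as well, and order $J$ so that $\kappa(l)$ comes last if it belongs to $J$. By telescoping, $m_J-1$ is the sum over $j\in J$ of the terms $(m_j-1)\,m_{J'}$, where $J'$ is the set of predecessors of $j$. Note that $\kappa(l)\notin J'$ and $|J'|<|J|$. For each such term we use the linear independence in Lemma \ref{lemma algebra}(b) to choose a vector $e$ with
\[
\xi_l\cdot e=0\,,\qquad q_k\cdot e=\de_{jk}\quad(k=1,2,3)\,.
\]
With $\Psi$ and its derivatives evaluated at $q_j\cdot x$, we set
\[
\varphi=m_{J'}\,\big(\Psi''\,\chi-\Psi'\,\pa_e\chi+\Psi\,\pa_e^2\chi\big)\,.
\]
The function $m_{J'}$ is constant in the directions $e$ and $s_l$, and $q_j\cdot x$ is constant in the direction $s_l$. Hence, in the sense of distributions,
\[
\pa_e\varphi=\chi\,(m_j-1)\,m_{J'}+m_{J'}\,\Psi\,\pa_e^3\chi\,,\qquad|\pa_{s_l}\varphi|\le Ch\,\chi_{|J'|}\,m_{J'}\,.
\]
For the inequality we have used that $\chi_{|J'|}=1$ on $\spt\chi$. The field
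\[
(\pa_e\varphi)\,\xi_l\otimes s_l-(\pa_{s_l}\varphi)\,\xi_l\otimes e
\]
is divergence-free, and $\xi_l\otimes e\in\TT_l$. Let $V$ be the sum of these fields over $J$, $l$ and $j$. Since $m_{J'}\le L^2$, we obtain \eqref{V} and \eqref{errors}.

\medskip

\noindent\emph{Step three}: We check \eqref{concentration}. By \eqref{V},
\[
S+R_0+V=(R_1+Y_0)+\sum_J(1-\chi_{|J|})\,M_J+\sum_J\chi_{|J|}\,m_J\,M_J+\sum_lY_l\,.
\]
As $L\to\infty$, both $h$ and $h^3L^2=\Theta^3/L$ tend to zero. So $R_1+Y_0\in\CC$ for large $L$. Since $l$ is free at $M_J$ when $\kappa(l)\notin J$, \eqref{errors} also gives
\[
Y_l+\frac1{2d}\sum_{J\not\ni\kappa(l)}\chi_{|J|}\,m_J\,M_J\in\CC\qquad\forall l\in I\,.
\]
Summing over $l$ uses at most one half of each term with $|J|\le2$, and nothing of the term with $|J|=3$. Therefore
\[
S+R_0+V-\chi_3\,m_1m_2m_3\,S-\frac{\chi_2}2\sum_{|J|=2}m_J\,M_J\in\CC\,.
\]
In the lattice tiling of $\R^{n+1}$ by translates of $w\Pi$, the cells on which $m_1=m_2=m_3=L$ form a periodic family with density $L^{-3}$ and periods of order at most $h$. Let $O$ be the union of those contained in $Q'$. Then \eqref{concentration} holds, and $L^3|O|\to|Q'|$ as $L\to\infty$.
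\end{proof}

\subsection{Subsolutions}\label{section subsolutions}
Fix $\Omega$ as in Theorem \ref{thm main}. A \emph{subsolution} $(E,z,\lambda,R)$ consists of a set of finite perimeter $E\subset\Omega$ with $|\pa E|=0$, a Cahn--Hoffman field $z$ on $E$, a number $\lambda>0$, and a tame field $R$ vanishing outside $\Omega$, such that
\begin{equation}\label{subsolution}
\Div\big(T_{E,z}-\lambda\,1_E\,\Id+R\big)=0\quad\text{in }\R^{n+1}\,,\qquad R\in\CC^\circ\quad\text{a.e. in }\Omega\,.
\end{equation}
An \emph{$\e$-extension} of it is a subsolution $(E',z',\lambda,R')$ with $|E'\Delta E|<\e$ such that, up to $\Hn$-null sets, $\pa^*E\subset\pa^*E'$ and $(\nu_{E'},z')=(\nu_E,z)$ on $\pa^*E$.

The following lemma turns one copy of $S_\s$ into surface. The rest of the degenerate stress is moved, but almost all of it remains available.

\begin{lemma}\label{lemma step}
Let $(E,z,\lambda,R)$ be a subsolution, $\s\in\GG$, and $S=S^*+tS_\s$ with $t\ge0$. Let $\rho\ge0$ be tame, with $\int_\Omega\rho>0$ and $R-\rho\,(S+S_\s)\in\CC^\circ$ a.e.\ in $\Omega$. For every $\e>0$ there are an $\e$-extension $(E',z',\lambda,R')$ and a tame $\rho'\ge0$ such that $R'-\rho'S\in\CC^\circ$ a.e.\ in $\Omega$, $(E',z')$ has $\s$-facets in $\{\rho>0\}$, and
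\[
\int_\Omega\rho'\ge(1-\e)\int_\Omega\rho\,,\qquad\F(E')\ge\F(E)+(1-\e)\int_\Omega\rho\,.
\]
\end{lemma}

\begin{proof}
We may assume $\e<1$. Almost every $x\in\Omega$ with $\rho(x)>0$ lies outside $\pa E$, is a continuity point of $R$ and $\rho$, and satisfies
\[
2R_0:=R(x)-\rho(x)\,(S+S_\s)\in\CC^\circ\,.
\]
Every small cube $Q$ centered at such a point has closure in $\Omega\setminus\pa E$. Moreover, on $Q$ we have $R-R(x)+R_0\in\CC^\circ$, and $\rho/\rho(x)$ is as close to one as we wish. By Vitali's covering theorem we can select finitely many disjoint cubes of this kind, with centers $x_Q$, such that $\sum_Q\rho(x_Q)|Q|\ge(1-\e)\int_\Omega\rho$. Outside these cubes we change nothing and set $\rho'=0$.

Fix one of the cubes, and write $\rho_0=\rho(x_Q)$. Apply Proposition \ref{proposition concentration} to $\rho_0(S+S_\s)$ and $R_0$ to get $A$ and $\Pi$. For these, take $\Theta$ from Proposition \ref{proposition closing}. Then, for $L$ large, take $V$ and $O$ from Proposition \ref{proposition concentration}. Since $R=\rho_0(S+S_\s)+R_0+(R-R(x_Q)+R_0)$, we have
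\begin{equation}\label{after concentration}
R+V-1_O\,\big(\rho_0L^3(S+S_\s)+L^2A\big)\in\CC^\circ\qquad\text{a.e. in }Q\,.
\end{equation}

Either $Q\cap E=\emptyset$ or $Q\subset E$. We apply Proposition \ref{proposition closing} with $\de=1/(\rho_0\Theta L)$, choosing $G^\sharp=G$ in the first case and $G^\sharp=\R^{n+1}\setminus G$ in the second. We rescale the result by $w=\Theta/L^2$ according to \eqref{scaling}, and place one copy in each cell of $O$. We keep the names $G$, $z$, $Z$ and $D'$ for the union of these copies. Since $1/(w\de)=\rho_0L^3$, \eqref{closing} becomes
\begin{equation}\label{after closing}
\rho_0L^3(S+S_\s)+\frac{L^2}2A+Z-\rho'S\in\CC\quad\text{a.e. in }O\,,\qquad\text{where }\rho'=\rho_0L^3\,1_{D'}\,.
\end{equation}
Inside $Q$ we define
\[
\begin{aligned}
E'&=E\cup G\,,&R'&=R+V+Z+\lambda\,1_G\,\Id&&\text{if }Q\cap E=\emptyset\,,\\
E'&=E\setminus G\,,&R'&=R+V+Z-\lambda\,1_G\,\Id&&\text{if }Q\subset E\,,
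\end{aligned}
\]
and on the new boundary we use the Cahn--Hoffman field of $G^\sharp$. The equation in \eqref{subsolution} is preserved. If $L$ is large, then $\frac{L^2}2A\pm\lambda\,\Id\in\CC$. Adding \eqref{after concentration} and \eqref{after closing}, we conclude that $R'-\rho'S\in\CC^\circ$, and thus $R'\in\CC^\circ$, a.e.\ in $Q$.

Both $\int_Q\rho'$ and the energy added in $Q$ are at least $(1-\e)\rho_0L^3|O|\ge(1-\e)^2\rho_0|Q|$. Also, $|G|\le L^{-3}|Q|$ is as small as we wish. We finish by summing over the cubes and renaming $\e$.
\end{proof}

\begin{proposition}\label{proposition gain}
There is $c_0=c_0(n)>0$ such that, for every subsolution $(E,z,\lambda,R)$ and every $\e>0$, the following hold.
\begin{enumerate}
\item[(a)] There is an $\e$-extension with $\F(E')\ge\F(E)+c_0\int\tr R$.
\item[(b)] Given $\s\in\GG$ and a ball contained in $\Omega$, there is an $\e$-extension with $\s$-facets in that ball.
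\end{enumerate}
\end{proposition}

\begin{proof}
For (b), pick a continuity point of $R$ in the given ball at which $R\in\CC^\circ$. Apply Lemma \ref{lemma step} with $t=0$, taking for $\rho$ a small multiple of the indicator of a small ball around that point.

For (a), let $N$ be the cardinality of $\GG$ and let $c=1/(2nN)$. In any expression of $M\in\CC$ as a nonnegative combination of the generators, some $S_\s$ has coefficient at least $2c\tr M$. Hence $\CC^\circ$ is covered by the open sets
\[
\mathcal U_\s=\{M\in\CC^\circ:\ M-c\,(\tr M)\,S_\s\in\CC^\circ\}\,,\qquad\s\in\GG\,.
\]
So there are $\s\in\GG$ and $\phi\in C_c(\mathcal U_\s;[0,1])$ such that the tame function $\rho=c\,\phi(R)\tr R$ satisfies $\int\rho\ge\frac c{2N}\int\tr R$. On $\{\rho>0\}$ the field $R-\rho S_\s$ takes values in a compact subset of $\CC^\circ$. Thus, for a large integer $k$,
\[
R-\frac\rho k\,(S^*+kS_\s)\in\CC^\circ\qquad\text{a.e. in }\Omega\,.
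\]
Starting from the weight $\rho/k$, we apply Lemma \ref{lemma step} successively with $t=k-1,k-2,\dots,0$. Each application provides the weight for the next one. If the parameter $\e'$ used in these applications is small enough, the result is an $\e$-extension, and the energy has increased by at least $\sum_{r=1}^k(1-\e')^r\frac1k\int\rho\ge\frac12\int\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{section final}
\emph{Step one}: We find a first subsolution. Let $z_0$ be a smooth Cahn--Hoffman field on $\Omega$, and set
\[
R_0=1_\Omega\,\big((\lambda_0-\Div z_0)\,\Id+\nabla z_0^T\big)\,.
\]
By \eqref{smooth field} and since $\Id\in\CC^\circ$, there is $\lambda_*>0$ such that $(\Omega,z_0,\lambda_0,R_0)$ is a subsolution for all $\lambda_0>\lambda_*$. Define
\[
\mathcal J(\lambda,E)=\frac{n+1}n\,\lambda\,|E|^{1/(n+1)}\,,\qquad\gamma_0(\Omega)=\mathcal J(\lambda_*,\Omega)\,.
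\]
If $\Omega=K$ and $z_0(x)=x$, then $R_0=(\lambda_0-n)\,1_K\,\Id$. In this case we take $\lambda_*=n$, which gives $\gamma_0(K)=(n+1)|K|^{1/(n+1)}=\Iso(K)$.

Given $\gamma>\gamma_0(\Omega)$, we fix $\lambda_0>\lambda_*$ with $\mathcal J(\lambda_0,\Omega)<\gamma$ and set $E_0=\Omega$. We may assume $\e<|\Omega|/2$.

\medskip

\noindent\emph{Step two}: We iterate. Enumerate as $(\s_k,O_k)$, $k\ge0$, the couples formed by an element of $\GG$ and a ball in $\Omega$ with rational center and radius. Suppose that $(E_k,z_k,\lambda_k,R_k)$ is a subsolution with $\mathcal J(\lambda_k,E_k)<\gamma$. Applying both parts of Proposition \ref{proposition gain} with a small enough parameter, we obtain an extension $(E_{k+1},z_{k+1},\lambda_k,R')$ which has $\s_k$-facets in $O_k$ and satisfies $\mathcal J(\lambda_k,E_{k+1})<\gamma$ and
\begin{equation}\label{gain}
|E_{k+1}\Delta E_k|<2^{-k-1}\e\,,\qquad\F(E_{k+1})\ge\F(E_k)+c_0\int\tr R_k\,.
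\end{equation}
Choose $\lambda_{k+1}\ge\lambda_k$ with $0<\gamma-\mathcal J(\lambda_{k+1},E_{k+1})<2^{-k}$, and set
\[
R_{k+1}=R'+(\lambda_{k+1}-\lambda_k)\,1_{E_{k+1}}\,\Id\,.
\]
Since $\Id\in\CC$, this defines the next subsolution.

\medskip

\noindent\emph{Step three}: We pass to the limit. By \eqref{gain}, the sets $E_k$ converge in $L^1$ to a set $E\subset\Omega$ with $|\Omega\setminus E|<\e$. As $|E_k|\ge|\Omega|/2$, the nondecreasing sequence $\lambda_k$ is bounded. Its limit $\lambda$ satisfies $\mathcal J(\lambda,E)=\gamma$. By \eqref{trace},
\begin{equation}\label{minkowski}
n\,\F(E_k)+\int\tr R_k=(n+1)\,\lambda_k\,|E_k|\,,
\end{equation}
so $\F(E_k)$ is bounded. Then $\sum_k\int\tr R_k<\infty$ by \eqref{gain}, and $R_k\to0$ in $L^1$ by \eqref{trace controls}.

The reduced boundaries $\pa^*E_k$ increase with $k$, their normals agree, and their areas are bounded. Hence $D1_{E_k}\to D1_E$ in total variation. In particular $E$ has finite perimeter and, up to $\Hn$-null sets, $\pa^*E=\bigcup_k\pa^*E_k$ with $\nu_E=\nu_{E_k}$ on $\pa^*E_k$. The fields $z_k$ thus define a Cahn--Hoffman field $z$ on $E$, and $T_{E_k,z_k}\to T_{E,z}$ in total variation.

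Letting $k\to\infty$ in \eqref{subsolution} gives \eqref{cmc}, which proves (i). Letting $k\to\infty$ in \eqref{minkowski} gives $\Iso(E)=\mathcal J(\lambda,E)=\gamma$. By construction, $(E,z)$ has $\s$-facets in every ball contained in $\Omega$, for every $\s\in\GG$. This proves (ii).

\medskip

\noindent\emph{Step four}: We prove (iii). If $\int_E\Div X=0$, then \eqref{first variation} and \eqref{cmc} give
\[
\de\F(E)[X]=\int_{\pa^*E}\max_{y\in\pa F(\nu_E)}\nu_E\cdot\nabla X\,(z-y)\,d\Hn\,,
\]
and the integrand is nonnegative. Suppose that the integral vanishes. Since $\s$-facets occur in every ball and $\nabla X$ is continuous,
\[
\xi_i\cdot\nabla X\,(v_{\s(i)}-v_j)\le0\qquad\text{in }\Omega\,,\quad\text{for all }\s\in\GG\text{ and }j\ne i\,.
\]
Every index other than $i$ equals $\s(i)$ for some $\s\in\GG$. So $\nabla X^T\xi_i$ is orthogonal to $v_j-v_l$ for all $j,l\ne i$, that is, $\nabla X^T\xi_i=c_i\,\xi_i$ for some function $c_i$. Summing over $i$ gives $\sum_ic_i\,\xi_i=0$. Hence the $c_i$ are all equal, and $\nabla X=c\,\Id$ in $\Omega$.

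For $\alpha\ne\beta$ we then have $\pa_\beta c=\pa_\alpha\pa_\beta X_\alpha=0$, so $c$ is constant on the connected set $\Omega$. As $\int_E\Div X=0$, this constant is zero, and $X$ is constant on $\Omega$. The proof of Theorem \ref{thm main} is complete. \qed

\section{Proof of Theorem \ref{thm dense}}

By Wulff's theorem, $\F(K)$ is the least critical value at volume $|K|$. Given $\beta>\F(K)$, we apply Theorem \ref{thm main} with $\Omega=K$ and $\gamma=\beta\,|K|^{-n/(n+1)}$, and we dilate the resulting set to volume $|K|$. Dilations preserve \eqref{critical} and the ratio $\Iso$, so we obtain a critical point with energy $\beta$. These sets converge to $K$ in $L^1$ as $\e\to0$. This proves (i).

Every measurable set of finite volume is an $L^1$-limit of connected finite unions of open balls. Let $O$ be such a union. With $K_x$ and $z^0$ as in step one of the proof of Proposition \ref{proposition films}, set
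\[
\Omega_\de=\bigcup_{x\in O}\de\,K_{x/\de}\,,\qquad\de>0\,.
\]
This is a finite union of open simplices, each of which meets $O$, and $O\subset\Omega_\de\subset O+\de K$. So $\Omega_\de$ is connected, and $|\Omega_\de\setminus O|\to0$ as $\de\to0$. It is regular, because $z^0(\cdot/\de)$ is a smooth Cahn--Hoffman field on it. By Theorem \ref{thm main}, each $\Omega_\de$ is an $L^1$-limit of bounded critical points. A diagonal argument, followed by dilations with factors tending to one that restore the volume, proves (ii). \qed

\end{document}
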